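\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\M}{\mathcal M}
\newcommand{\K}{\mathsf K}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm d}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\bk}{\boldsymbol k}
\newcommand{\bt}{\boldsymbol\tau}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{The Airy$_\beta$ line ensemble at the edge of general Jack processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $\beta>0$, we prove that the top rows of a Jack process with a soft edge converge to the Airy$_\beta$ line ensemble, uniformly on compact time intervals and with all joint moments of their Laplace transforms. Both families of specializations are general Jack-positive ones and may vary in time. We also prove that Xu's Brownian expansion is the multi-time Laplace transform of the Airy$_\beta$ line ensemble for every $\beta>0$. As applications, we determine the top edge of the Jack process generated by any single specialization, except at one tangency time, and we obtain Tracy--Widom$_\beta$ fluctuations for the Jack--Plancherel measure for all $\beta>0$.
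\end{abstract}

\section{Introduction}

\subsection{Overview}

The largest eigenvalues of the Gaussian $\beta$-ensemble converge to the Airy$_\beta$ point process \cite{RRV}. Its dynamical extension is the Airy$_\beta$ line ensemble $\A_1(\tau)\ge\A_2(\tau)\ge\cdots$, the edge limit of Dyson Brownian motion. It was obtained for $\beta\geq1$ in \cite{La} and for all $\beta>0$ in \cite{GXZ,HZ}. We use the normalization of \cite{GXZ}, recalled in \eqref{eq:GXZ}. At $\beta=2$ this ensemble also describes the edge of Schur processes, where determinantal formulas are available \cite{OR,DNV}. Jack processes are the general-$\beta$ version of Schur processes. They include the $\beta$-nonintersecting Poisson, geometric and Bernoulli walks.

Three results on their edge are closest to ours. Guionnet and Huang \cite{GH} proved one-time edge universality for discrete $\beta$-ensembles with $\beta\ge1$. This applies to Jack measures that have a log-gas form; see also \cite{DGGN}. Xu \cite{Xu} considered Jack processes in which one specialization is $1^N$ and the other has nonnegative power sums. He proved that the multi-time moments of a weighted empirical measure converge to an explicit Brownian functional. For the Plancherel specialization, at one time and for $\beta\ge1$, he identified this functional with the Laplace transform of the Airy$_\beta$ point process, and he predicted the identification in general. Most recently, Huang, Xu and Xu \cite{HXX} proved convergence to the line ensemble, for all $\beta>0$ and general initial data, for chains in which each particle moves by $0$ or $1$ per step. These include the Bernoulli walks. They note that the Plancherel and geometric transitions of \cite{Xu} are not covered by their chains.

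We prove two theorems, both for every $\beta>0$. The first is convergence of the rows themselves to the line ensemble. It allows general specializations on both sides, power sums of either sign, unbounded jumps, and steps that both add and remove boxes. The second is the identity predicted in \cite{Xu}.

Like \cite{Xu}, we compute moments with the Nazarov--Sklyanin operator $L$ \cite{NS}, an approach that goes back to \cite{Mo,Hu}. From Moll \cite{Mo} we take the observation that specializations add a Toeplitz operator to $L$. The Brownian functional, and the pairing expansion that produces it, are due to Xu. In place of his random walk estimates we use the fact that $L$ is dominated by a grading operator with which it commutes. This gives a short summability proof that needs no positivity of the steps. A translation of the variable then lets us handle all Jack-positive specializations. Dyson Brownian motion fits the same scheme, and this identifies the limit. No rigidity or level repulsion estimate is used.

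\subsection{The Brownian functional and the main results}

Throughout, $\theta=\beta/2$ and $b=\theta^{-1}-1$. We first recall the functional of \cite{Xu}, in a normalization free of model constants. Let
\[
 \mathbf F(s;x,y)=(4\pi s)^{-1/2}\bigl(e^{-(x-y)^2/4s}-e^{-(x+y)^2/4s}\bigr).
\]
Fix $k_1,\dots,k_m>0$ and $\tau_1\ge\dots\ge\tau_m$. Put $Q_p=k_1+\dots+k_p$, $Q_0=0$, $Q=Q_m$, and $\tau(t)=\tau_p$ on $(Q_{p-1},Q_p)$. A \emph{jump pair} consists of times $0<t_-<t_+<Q$ and heights $h,H_-,H_+>0$. It prescribes a jump from $H_-+h$ down to $H_-$ at time $t_-$, and a jump from $H_+$ up to $H_++h$ at time $t_+$.

Given $r$ jump pairs, cut $[0,Q]$ at the jump times and at the points $Q_p$, where we prescribe the height $0$. A resulting interval of length $s$ with end heights $x,y$ receives the weight
\[
 \mathbf F(s;x,y)\,\E\exp\Bigl(b\int_0^s\mathfrak B\Bigr).
\]
Here $\mathfrak B$ is a Brownian bridge of variance $2$ from $x$ to $y$, conditioned to be nonnegative. At an end with height $0$, $\mathbf F$ is replaced by its derivative in that variable at $0$. Let $\mathbf D$ be the product of these weights, and set
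\begin{equation}\label{eq:L}
 \mathbf L_b[\bk;\bt]=\sum_{r\ge0}\frac{(1+b)^r}{r!}\int\mathbf D\prod_{j=1}^r
 e^{-(\tau(t_-^j)-\tau(t_+^j))h^j/2}\,h^j\,\dd h^j\,\dd t_-^j\,\dd t_+^j\,\dd H_-^j\,\dd H_+^j .
\end{equation}
By Brownian scaling, this is $C_2^m\mathbf L_b[\mu_+\mathfrak c_2\bk;2(1+\sqrt2)\mathfrak c_2\bt]$ in the notation of \cite[Section~1.2]{Xu}.

We next describe the models. By \cite{KOO}, a Jack-positive specialization $\rho$ is given by parameters $\gamma\geq0$, $\alpha_1\ge\alpha_2\ge\dots\ge0$ and $\beta_1\ge\beta_2\ge\dots\ge0$ with finite sum, through
\[
 p_d(\rho)=\int s^{d-1}\nu_\rho(\dd s),\qquad
 \nu_\rho=\gamma\delta_0+\sum_i\alpha_i\delta_{\alpha_i}+\sum_i\beta_i\delta_{-\theta\beta_i}.
\]
Taking the union of specializations adds the measures $\nu_\rho$. A Jack process is a sequence of random partitions $\lambda(t)$, with $t$ in an integer interval. It is determined by Jack-positive specializations with
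\[
 B_{t+1}=B_t\cup\sigma_t^+,\qquad A_t=A_{t+1}\cup\sigma_t^- .
\]
The law of $\lambda(t)$ is the Jack measure with specializations $(A_t,B_t)$, and the joint law is recalled in Section~\ref{sec:process}. Its \emph{symbol} is
\begin{equation}\label{eq:V}
 V_t(z)=\int\frac{\nu_{A_t}(\dd s)}{z-s}+\int\frac{z\,\nu_{B_t}(\dd s)}{1-sz}.
\end{equation}
We consider a Jack process on $|t|\le T_N$ for each $N$ in a sequence tending to infinity, with $T_N/N^{2/3}\to\infty$. We assume the following.
\begin{enumerate}[label=(A\arabic*)]
\item All $\nu_{A_t}$ are supported in a fixed interval $[s_-,s_+]\ni0$, and all $\nu_{B_t}$ in a fixed interval $[s'_-,s'_+]\ni0$. Moreover $s_-s'_-<1$ and $s_+s'_+<1$.
\item The measures $\nu_{A_0}/N$ and $\nu_{B_0}/N$ converge weakly to nonzero measures. The function $V=\lim V_0/N$ has a critical point $z_c$ in $\mathsf G=(s_+,1/s'_+)$.
\item The numbers $p_1(\sigma_t^\pm)$ are uniformly bounded. For every $\tau$ we have $N^{-2/3}(V_{\lfloor\tau N^{2/3}\rfloor}-V_0)\to\tau W$ on $\mathsf G$, where $W'(z_c)>0$.
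\end{enumerate}
The inequalities in (A1) make the process well defined, (A2) says that the top edge is soft, and (A3) fixes the speed of time. We will see that $z_c$ is unique and that $V''(z_c)>0$ automatically. Put
\[
 \chi=\bigl(\tfrac12z_c^2V''(z_c)N\bigr)^{1/3},\qquad
 t(\tau)=\Bigl\lfloor\frac{\tau\chi^2}{z_cW'(z_c)}\Bigr\rfloor,\qquad
 \mathfrak e_t=\min_{\mathsf G}V_t,
\]
\[
 X_i(\tau)=\chi^{-1}\bigl(\theta^{-1}\lambda_i(t(\tau))-i+1-\mathfrak e_{t(\tau)}\bigr),\qquad i\ge1 .
\]

\begin{theorem}[Edge limit of Jack processes]\label{thm:main}
Let $\beta>0$ and assume \textup{(A1)--(A3)}. Then $(X_i)_{i\ge1}$ converges in distribution to $(\A_i)_{i\ge1}$, uniformly for $\tau$ in compact sets and jointly for finitely many $i$. Moreover, for all $\bk$ and $\bt$ as above,
\[
 \lim_{N\to\infty}\E\prod_{p=1}^m\sum_{i\ge1}e^{k_pX_i(\tau_p)}=\mathbf L_b[\bk;\bt].
\]
\end{theorem}

\begin{theorem}[Multi-time Laplace transform]\label{thm:laplace}
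For every $\beta>0$ and all $\bk$ and $\bt$ as above,
\[
 \E\prod_{p=1}^m\sum_{i\ge1}e^{k_p\A_i(\tau_p)}=\mathbf L_b[\bk;\bt]
 \le e^{C(Q+Q^3)}\prod_{p=1}^mCk_p^{-3/2},
\]
where $C$ depends only on $\beta$.
\end{theorem}

\subsection{Two applications}

The processes of \cite{Xu} have $A_n=1^N$, and $B_n$ is the union of $n$ copies of one specialization $\rho$. The condition $\alpha_1<1$ is needed for them to exist. Put $a_\rho=\theta^2/\sum_{l\le r}\beta_l^{-1}$ if the only nonzero parameters of $\rho$ are finitely many $\beta_1,\dots,\beta_r$. Otherwise put $a_\rho=0$.

\begin{corollary}\label{cor:rho}
Let $\rho\neq0$ be any Jack-positive specialization with $\alpha_1<1$. Fix $a>0$ and observe the above process at times $n=\lfloor aN\rfloor+t$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $a>a_\rho$, then Theorem~\ref{thm:main} applies, and the top rows converge to the Airy$_\beta$ line ensemble.
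\item If $a<a_\rho$, then with probability tending to one a positive fraction of the rows have the maximal length $nr$. The partitions $\kappa(n)$ given by $\kappa_j(n)=\#\{i\le N:\lambda_i(n)\le nr-j\}$ describe the boundary of this frozen region. They form a Jack process with parameter $1/\theta$ and symbol
\[
 \frac{\theta N}{z+1}+n\sum_{l=1}^r\frac z{\theta\beta_l-z},\qquad \mathsf G=(0,\theta\beta_r).
\]
Theorem~\ref{thm:main} applies to it, and the limit is the Airy$_{4/\beta}$ line ensemble.
\end{enumerate}
\end{corollary}

Part (i) contains the Poisson and geometric walks. For the Poisson walks it extends to continuous time, since the rows increase and $\mathfrak e_{t+1}-\mathfrak e_t=O(1)$.

For the second application, let $\lambda^{(n)}$ be Kerov's growth process \cite{Ke}. Its law at time $n$ is the Jack--Plancherel measure on partitions of $n$. This measure is proportional to
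$\prod_\square[(a_\square+\theta l_\square+\theta)(a_\square+\theta l_\square+1)]^{-1}$, where $a_\square$ and $l_\square$ are the arm and leg lengths.

\begin{corollary}\label{cor:planch}
Let $\beta>0$ and $n_\tau=n+\lfloor\tau\theta^{1/6}n^{5/6}\rfloor$. As $n\to\infty$, the processes
$\theta^{-5/6}n^{-1/6}\bigl(\lambda_i^{(n_\tau)}-2\sqrt{\theta n_\tau}\bigr)$
converge in distribution to $\A_i(\tau)$, uniformly on compact sets and jointly for finitely many $i$.
\end{corollary}

The one-time statement was known for $\beta\ge1$ \cite{GH}. For a multi-time result at $\beta=2$, see \cite{JS}.

\subsection{Further directions}

Our method reaches the top edge, and the edges that symmetry reduces to it. When the specializations have several groups of parameters, the limit shape can also have interior edges, and we do not treat these. We also do not treat the tangency time $a=a_\rho$, or the general initial data allowed in \cite{HXX}.

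Section~\ref{sec:prelim} contains the moment formula and estimates for Toeplitz semigroups. Section~\ref{sec:expansion} analyzes the resulting operator expansion. Theorem~\ref{thm:laplace} is proved in Section~\ref{sec:DBM}, Theorem~\ref{thm:main} in Section~\ref{sec:edge}, and the corollaries in Section~\ref{sec:cor}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Jack processes}\label{sec:process}

Let $\Lambda=\mathbb C[p_1,p_2,\dots]$. We use the scalar product in which $\|1\|=1$ and the adjoint of multiplication by $p_d$ is $p_{-d}=(d/\theta)\,\partial/\partial p_d$. The monic Jack functions $J_\lambda$ are an orthogonal basis, with squared norms $j_\lambda$; see \cite[Chapter~VI]{Mac}. For a specialization $\sigma$ put
\[
 \Gamma^\pm(\sigma)=\exp\Bigl(\theta\sum_{d\ge1}\frac{p_d(\sigma)}d\,p_{\pm d}\Bigr).
\]
Then
\[
 \Gamma^-(\sigma)J_\kappa=\sum_\lambda J_{\kappa/\lambda}(\sigma)J_\lambda,\qquad
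 \Gamma^+(\sigma)J_\lambda=\sum_\kappa\frac{j_\lambda}{j_\kappa}J_{\kappa/\lambda}(\sigma)J_\kappa .
\]
These coefficients are nonnegative when $\sigma$ is Jack-positive. The Jack process on $[t_-,t_+]$ is the law proportional to
\begin{equation}\label{eq:weights}
 \frac{J_{\lambda(t_-)}(B_{t_-})}{j_{\lambda(t_-)}}\,J_{\lambda(t_+)}(A_{t_+})
 \prod_{t=t_-}^{t_+-1}\sum_\kappa\frac{j_{\lambda(t)}}{j_\kappa}
 J_{\kappa/\lambda(t)}(\sigma_t^+)J_{\kappa/\lambda(t+1)}(\sigma_t^-);
\end{equation}
compare \cite{OR,BC}. Thus it starts from $\Gamma^+(B_{t_-})1$, each step applies $\Gamma^-(\sigma_t^-)\Gamma^+(\sigma_t^+)$, and it ends with $\langle1,\Gamma^-(A_{t_+})\,\cdot\,\rangle$.

\subsection{The Nazarov--Sklyanin operator}

For a partition $\lambda$ put $x_i=\lambda_i/\theta-i+1$. Kerov's transition measure $\K_\lambda$ \cite{Ke} is the probability measure defined by
\[
 G_\lambda(u)=\int\frac{\K_\lambda(\dd x)}{u-x}=\frac1{u+n}\prod_{i=1}^n\Bigl(1+\frac1{u-x_i}\Bigr),
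 \qquad\text{for any } n\ge\ell(\lambda).
\]
Taking logarithms gives, for $\Im u>0$,
\begin{equation}\label{eq:arg}
 -\arg G_\lambda(u)=\sum_{i\ge1}\int_{x_i-1}^{x_i}\frac{\Im u}{|u-x|^2}\,\dd x .
\end{equation}

\begin{lemma}\label{lem:mass}
For every $i\geq1$ we have $\K_\lambda([x_i,\infty))\ge i/(x_1+i)$.
\end{lemma}
\begin{proof}
Take $n>i$. The first $i$ factors of the product multiply to $1+\sum_{j\le i}\omega_j/(u-x_j)$. Here $\sum\omega_j=i$, and $\omega_j\ge0$ because the $x_j$ are at distance at least $1$ from each other. Since $x_j\ge1-j$, for $u>x_{i+1}$ the remaining factor of $G_\lambda$ is at least
\[
 \frac1{u+n}\prod_{j=i+1}^n\frac{u+j}{u+j-1}=\frac1{u+i}.
\]
Now sum the residues at $x_1,\dots,x_i$.
\end{proof}

We identify $\ell^2(\mathbb Z_{\ge0})$ with the series $f=\sum f_jw^j$. For a function $v$ on $|w|=1$, the Toeplitz operator is $T(v)f=[vf]_+$, where $[\,\cdot\,]_+$ keeps the nonnegative powers of $w$. Put $S=T(1/w)$ and $D=w\partial_w$. On $\Lambda[w]$ and its Hilbert space completion define
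\[
 L=bD+\sum_{d\ge1}\bigl(p_dS^d+p_{-d}w^d\bigr),\qquad \mathsf E=\deg+D,
\]
where $\deg p_d=d$. Let $\iota:\Lambda\to\Lambda[w]$ be the inclusion of constants. After taking a Schur complement, \cite[Theorem~2]{NS} states that
\begin{equation}\label{eq:NS}
 (L^n\iota J_\lambda)\big|_{w=0}=\Bigl(\int x^n\,\K_\lambda(\dd x)\Bigr)J_\lambda ;
\end{equation}
see also \cite{MM}.

\begin{lemma}\label{lem:L}
The operator $L$ commutes with $\mathsf E$, and $\|Lf\|\le(|b|+2\theta^{-1/2})\|\mathsf Ef\|$.
\end{lemma}
\begin{proof}
Each term of $L$ preserves $\mathsf E$. Suppose that $\mathsf Ef=nf$. Since $\sum_dp_dp_{-d}=\theta^{-1}\deg$,
\[
 \Bigl\|\sum_dp_{-d}w^df\Bigr\|\le\sum_{d\le n}\|p_{-d}f\|
 \le\sqrt n\,\bigl(\theta^{-1}\langle f,\deg f\rangle\bigr)^{1/2}\le\theta^{-1/2}n\|f\|.
\]
The operator $\sum_dp_dS^d$ is the adjoint of this one, and $0\le D\le\mathsf E$.
\end{proof}

\subsection{The multi-time moment formula}

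For $w_0\in(-1,1)$ write $\ev f=f(w_0)$. The parameter $w_0$ will allow us to use circles that are not centered at the origin.

\begin{proposition}\label{prop:moment}
Assume \textup{(A1)}. Let $z=R(w-w_0)$ with $R>0$. Suppose that the image of the disc $|w|<1$ contains $[s_-,s_+]$, and that its closure contains no point $1/s$ with $s\in[s'_-,s'_+]$. Put $\widetilde V_t(w)=V_t(R(w-w_0))$. Then for $t_1\ge\dots\ge t_m$,
\begin{equation}\label{eq:moment}
 \E\prod_{p=1}^m\int x^{n_p}\K_{\lambda(t_p)}(\dd x)
 =\Bigl\langle1,\prod_{p=1}^m\Bigl[\ev\bigl(T(\widetilde V_{t_p})+(1-w_0S)L\bigr)^{n_p}\iota\Bigr]1\Bigr\rangle,
\end{equation}
where the factor $p=1$ is on the left.
\end{proposition}

The right side is well defined. For small $\delta$, the Toeplitz operators are bounded in the norm $\|e^{\delta\mathsf E}\cdot\|$. By Lemma~\ref{lem:L}, $L$ is bounded from this norm to the same norm with any smaller $\delta$.

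\begin{proof}
In every specialization replace $p_d$ by $q^dp_d$. We first prove \eqref{eq:moment} as an identity of formal series in $q$.

Call the variable of $\Lambda[w]$ temporarily $z$. By \eqref{eq:NS}, the left side is obtained by inserting the operators $(L^{n_p}\iota\,\cdot\,)|_{z=0}$ into the product of $\Gamma^\pm$ that defines \eqref{eq:weights}. Move every $\Gamma^+$ to the left and every $\Gamma^-$ to the right, where they act trivially. The scalars that arise from exchanging $\Gamma^-$ with $\Gamma^+$ cancel the normalization. In the insertion at time $t$, the operator $p_d$ becomes $p_d+q^dp_d(A_t)$, and $p_{-d}$ becomes $p_{-d}+q^dp_d(B_t)$. So $L$ becomes $T(V_t^{(q)})+L$, where
\[
 V_t^{(q)}(z)=\sum_{d\ge1}q^d\bigl(p_d(A_t)z^{-d}+p_d(B_t)z^d\bigr).
\]
This proves the formal identity in the variable $z$, that is, for $R=1$ and $w_0=0$.

Next define an algebra isomorphism $\Psi:\Lambda[z]\to\Lambda[w]$ by
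\[
 z\mapsto R(w-w_0),\qquad p_d\mapsto R^d\sum_{l=1}^d\binom dl(-w_0)^{d-l}p_l .
\]
We have $Lf=[z\,\mathcal D_zf]_+$ with
\[
 \mathcal D_z=b\,\partial_z+\sum_dp_dz^{-d-1}+\sum_dz^{d-1}p_{-d}.
\]
Here $[\,\cdot\,]_+$ is the polynomial part at infinity, which commutes with affine substitutions. The map $\Psi$ carries each of the three terms of $\mathcal D_z$ to $R^{-1}$ times the corresponding term of $\mathcal D_w$. For the first term this is clear. For the second it follows from $\sum_d\binom dlc^{d-l}y^{-d-1}=(y-c)^{-l-1}$. The third term is a derivation, and it suffices to check it on each $p_d$, where the claim is the binomial theorem. Hence
\[
 \Psi L\Psi^{-1}f=[(w-w_0)\mathcal D_wf]_+=(1-w_0S)Lf .
\]
Also, $\Psi$ turns evaluation at $z=0$ into $\ev$, and it preserves the constant term on $\Lambda$. Since $|w_0|<1$, it turns $T(z^{\pm d})$ into $T((R(w-w_0))^{\pm d})$. This proves \eqref{eq:moment} formally in $q$.

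It remains to set $q=1$. The symbol $V^{(q)}_t$ is \eqref{eq:V} with both measures multiplied by $q$ and dilated by $q$. For $q\in[0,1]$ its singularities stay away from the circle $|w|=1$. So the right side is holomorphic near $[0,1]$.

By the Cauchy identity, the normalization in \eqref{eq:weights} is a finite product of factors
\[
 \exp\Bigl(\theta\int_0^{q^2}\!\!\iint\frac{\nu(\dd s)\,\nu'(\dd s')}{1-xss'}\,\dd x\Bigr),
\]
with $\nu$ supported in $[s_-,s_+]$ and $\nu'$ in $[s'_-,s'_+]$. By (A1) it is holomorphic near $[0,1]$. Its Taylor coefficients are nonnegative, so its radius of convergence exceeds $1$ by Pringsheim's theorem. The $n$th moment of $\K_\lambda$ is at most $(C|\lambda|)^n$ in modulus, and the power of $q$ in the weight of a trajectory is at least $\max_t|\lambda(t)|$. Hence the left side is also holomorphic near $[0,1]$, and the identity continues to $q=1$.
\end{proof}

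\subsection{Toeplitz semigroups}

Fix $w_0\in(-1,1)$ and an annulus $\mathbb A=\{e^{-\varrho}\le|w|\le e^\varrho\}$. Fix a reference symbol
\[
 v_*(w)=\frac{(w-1)^2}w\,g_*(w),\qquad \Re g_*>0\text{ on }\mathbb A,\qquad g_*(1)=1,
\]
where $g_*$ is holomorphic near $\mathbb A$ and real on the real axis. All symbols are holomorphic on $\mathbb A$, and $\|v\|$ denotes the supremum over $\mathbb A$.

If $\Re g>0$ on an annulus, splitting the Laurent series of $\log g$ gives $g=g^+g^-$. Here $g^+$ is holomorphic and nonzero inside, $g^-$ is holomorphic and nonzero outside, and $g^-(\infty)=1$. Then $T(g)^{-1}=T(1/g^+)T(1/g^-)$. Put
\[
 c_*=\frac1{(1-w_0)^2g_*^+(w_0)}>0 .
\]

\begin{lemma}\label{lem:heat}
There are $\delta_0,C>0$ with the following property. Let $\|v-v_*\|\le\delta_0$ and $|\delta|\le\delta_0$, and put $\omega^2=|v(1)|+|v'(1)|^2+\delta^2$. Then for all $s>0$,
\[
 \|e^{\delta D}e^{sT(v)}e^{-\delta D}\|\le e^{C\omega^2s},\qquad
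 \|e^{\delta D}e^{sT(v)}1\|+\|\ev\circ\, e^{sT(v)}\|\le Cs^{-3/4}e^{C\omega^2s}.
\]
\end{lemma}
\begin{proof}
Conjugation by $e^{\delta D}$ replaces $v(w)$ by $v(e^\delta w)$. This symbol is close to $v_*$ on a thinner annulus, and its value and derivative at $1$ are $O(\omega^2)$ and $O(\omega)$. So we may take $\delta=0$.

Write $v=v(1)+v'(1)(w-1)+(w-1)^2w^{-1}g$. Then $g$ is close to $g_*$, so $\Re g\ge c$ and $|g|\le C$. With $\nabla=T(1-w)$ we have
\[
 T(v)=v(1)-v'(1)\nabla-\nabla^*T(g)\nabla .
\]
For a large constant $C_1$, the operator $\mathsf A=C_1\omega^2-T(v)$ therefore satisfies
\[
 c\bigl(\omega^2\|f\|^2+\|\nabla f\|^2\bigr)\le\Re\langle f,\mathsf Af\rangle
 \le|\langle f,\mathsf Af\rangle|\le C\bigl(\omega^2\|f\|^2+\|\nabla f\|^2\bigr).
\]
So its numerical range lies in a fixed sector of half-angle less than $\pi/2$. Consequently $\|e^{-s\mathsf A}\|\le1$, which is the first bound, and $\|\mathsf Ae^{-s\mathsf A}\|\le C/s$.

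Let $f=e^{-s\mathsf A}f^0$ with $\|f^0\|=1$, and let $h=T(g)\nabla f$. The last two displays give $\|h\|\le C\|\nabla f\|\le Cs^{-1/2}$ and $\|\nabla^*h\|\le C(s^{-1}+\omega^2)$. Since $(\nabla^*h)_j=h_j-h_{j+1}$, telescoping $|h_j|^2$ gives
\[
 \|h\|_\infty^2\le2\|h\|\,\|\nabla^*h\|\le Cs^{-3/2}(1+\omega^2s).
\]
The coefficients of $1/g^\pm$ decay exponentially, so $T(g)^{-1}$ is uniformly bounded on $\ell^\infty$. Hence
\[
 |f_j|\le(j+1)\|\nabla f\|_\infty\le C(j+1)s^{-3/4}e^{\omega^2s}.
\]
Summing against $|w_0|^j$ gives the bound on $\ev\circ\,e^{sT(v)}$. The bound on $e^{sT(v)}1$ is the case $w_0=0$ of this bound, applied to the transpose $T(v(1/w))$.
\end{proof}

Embed $\ell^2$ isometrically in $L^2(\R_+)$ by $w^j\mapsto\eps^{-1/2}\mathbf 1_{[j\eps,(j+1)\eps)}$, and extend operators by zero on the orthogonal complement. The kernel
\begin{equation}\label{eq:drift}
 \mathbf F^\tau(s;x,y)=e^{-s\tau^2/4+\tau(x-y)/2}\,\mathbf F(s;x,y)
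\end{equation}
is the Dirichlet heat kernel of $\partial^2-\tau\partial$ on $\R_+$.

\begin{lemma}\label{lem:conv}
Let $\eps\to0$. Suppose that $\|v_\eps-v_*\|\to0$, $v_\eps(1)=0$ and $v_\eps'(1)/\eps\to\tau\in\R$. Put $H=\eps^{-2}T(v_\eps)$. There are constants with $c_1c_2=c_*$ such that for each $s>0$:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $e^{sH}$ converges strongly to the operator with kernel $\mathbf F^\tau(s;\cdot,\cdot)$;
\item $\eps^{-3/2}e^{sH}1\to c_1\partial_y\mathbf F^\tau(s;\cdot,0)$ in $L^2$;
\item $\eps^{-3/2}\ev\circ\,e^{sH}\to c_2\partial_x\mathbf F^\tau(s;0,\cdot)$ weakly.
\end{enumerate}
Moreover, the function $\ell(s)=\ev e^{sT(v_*)}1$ is integrable, and $\int_0^\infty\ell=(1-w_0)c_*$.
\end{lemma}
\begin{proof}
Fix $u>0$, and let $\eta_-<0<\eta_+$ be the roots of $\eta^2+\tau\eta=u$. We have $\eps^{-2}v_\eps(e^{\eps\eta})\to\eta^2+\tau\eta$. By Hurwitz's theorem, $\eps^2u-v_\eps$ has exactly two zeros in a thinner annulus, namely $w_\pm=e^{\eps(\eta_\pm+o(1))}$. Thus
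\[
 \eps^2u-v_\eps=(1-w/w_+)(1-w_-/w)\,g,
\]
where $g\to g_*$ uniformly. It follows that
\begin{equation}\label{eq:WH}
 (u-H)^{-1}=\eps T\Bigl(\frac1{1-w/w_+}\Bigr)\,T(1/g^+)\,T(1/g^-)\,\eps T\Bigl(\frac1{1-w_-/w}\Bigr).
\end{equation}
The two middle factors converge strongly to the scalars $1/g_*^\pm(1)$, whose product is $1$. The outer factors are Riemann sums of translations. They converge strongly to the maps sending $f$ to
\[
 \int_0^xe^{-\eta_+(x-y)}f(y)\,\dd y\qquad\text{and}\qquad\int_x^\infty e^{\eta_-(y-x)}f(y)\,\dd y .
\]
Their composition is the Dirichlet resolvent of $\partial^2-\tau\partial$. Its kernel $\mathcal R$ satisfies $\partial_y\mathcal R(x,0)=e^{-\eta_+x}$ and $\partial_x\mathcal R(0,y)=e^{\eta_-y}$.

The last two factors of \eqref{eq:WH} send $1$ to $\eps\cdot1$. Hence
\[
 \eps^{-3/2}(u-H)^{-1}1\to c_1e^{-\eta_+x}\quad\text{in }L^2,\qquad c_1=1/g_*^+(1).
\]
Next, for $f\in L^2$,
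\[
 \eps^{-3/2}\ev(u-H)^{-1}f=\frac{h(w_0)}{g^+(w_0)(1-w_0/w_+)},\qquad
 h=\eps^{1/2}\,T(1/g^-)\,T\Bigl(\frac1{1-w_-/w}\Bigr)f .
\]
By Cauchy--Schwarz the coefficients $h_j$ are bounded by $C\|f\|$. Each of them tends to $g_*^-(1)^{-1}\int e^{\eta_-y}f$. So this functional converges weakly to $c_2e^{\eta_-y}$, with $c_2=c_*/g_*^-(1)$.

By the proof of Lemma~\ref{lem:heat}, the operators $C-H$ are uniformly sectorial. Vitali's theorem extends the strong convergence of the resolvents to the complement of the sector. The Cauchy integral then gives strong convergence of $e^{sH}$ and of $(u-H)e^{sH}$. Now (i)--(iii) follow by writing $e^{sH}$ as the product of $(u-H)e^{sH}$ and $(u-H)^{-1}$, in either order.

Finally, Lemma~\ref{lem:heat} with $\omega=0$ gives $|\ell(s)|\le C(1+s)^{-3/2}$. For $v_\eps=v_*$, formula \eqref{eq:WH} gives
\[
 \int_0^\infty e^{-\eps^2us}\ell(s)\,\dd s=\frac1{g^+(w_0)(1-w_0/w_+)}.
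\]
Let $\eps\to0$.
\end{proof}

\section{Operator expansion and asymptotics}\label{sec:expansion}

\subsection{The expansion in powers of $L$}

Fix $v_*$ and $w_0$ as above, a constant $C_0$, and an operator $\mathsf P=1-\varkappa+\varkappa S$ with $\varkappa\in\R$. Call a symbol $v$ \emph{admissible} if
\[
 \|v-v_*\|\le\delta_0,\qquad v(1)=0,\qquad|v'(1)|\le C_0\eps .
\]
For admissible $v_1,\dots,v_m$ put $H_p=\eps^{-2}T(v_p)$, and define
\begin{equation}\label{eq:M}
 \M_\eps(\bk;\boldsymbol v)=(c_*\eps^3)^{-m}\sum_{n_1,\dots,n_m\ge0}
 \Bigl\langle1,\prod_{p=1}^m\Bigl[\frac{k_p^{n_p}}{n_p!}\ev(H_p+\eps\mathsf PL)^{n_p}\iota\Bigr]1\Bigr\rangle .
\end{equation}
Let $\M_\eps^{(n)}$ collect the terms in which $L$ occurs exactly $n$ times. By Duhamel's formula, it is obtained by replacing the $p$th bracket, summed over $n_p$, by the \emph{block}
\begin{equation}\label{eq:block}
 \int_{s_0+\dots+s_{l_p}=k_p}\ev\,e^{s_0H_p}(\eps\mathsf PL)\,e^{s_1H_p}\cdots(\eps\mathsf PL)\,e^{s_{l_p}H_p}\iota\;\dd\boldsymbol s,
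\end{equation}
and summing over $l_1+\dots+l_m=n$.

\subsection{A uniform summability estimate}

\begin{proposition}\label{prop:bound}
There are $C,c>0$, independent of $m$, such that the following holds for $\eps\le c$ and $Q\le c/\eps$. The series \eqref{eq:M} converges absolutely, uniformly over admissible symbols, and
\begin{equation}\label{eq:bound}
 |\M_\eps^{(n)}|\le\min\{CQ,\tfrac12\}^n\,e^{C(Q+Q^3)}\prod_{p=1}^mCk_p^{-3/2}.
\end{equation}
\end{proposition}
\begin{proof}
Write $\|f\|_\delta=\|e^{\delta\eps\mathsf E}f\|$, where $0\le\delta\le\Delta$ and $1\le\Delta\le\delta_0/\eps$. Lemma~\ref{lem:L} and the bound $\|Sf\|_\delta\le\|f\|_\delta$ give
\begin{equation}\label{eq:loss}
 \|\eps\mathsf PLf\|_{\delta'}\le\frac C{\delta-\delta'}\,\|f\|_\delta,\qquad0\le\delta'<\delta .
\end{equation}
The operator $H_p$ commutes with $\deg$. So by Lemma~\ref{lem:heat}, with respect to $\|\cdot\|_\delta$,
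\begin{equation}\label{eq:free}
 \|e^{sH_p}\|\le e^{C\Delta^2s},\qquad
 \|e^{sH_p}\iota\|+\|\ev\,e^{sH_p}\|\le C\eps^{3/2}s^{-3/4}e^{C\Delta^2s}.
\end{equation}
We argue as in the abstract Cauchy--Kovalevskaya theorem. Read the product from right to left. Start with $\delta=\Delta$, and lower $\delta$ by $\Delta/n$ at each occurrence of $L$. The $n$ occurrences cost $(Cn/\Delta)^n$ in total. The two ends of each block supply the factor $\eps^3$ that cancels the prefactor in \eqref{eq:M}. For $l\ge1$ the remaining time integral in a block is
\[
 \int_{s_0+\dots+s_l=k}(s_0s_l)^{-3/4}\,\dd\boldsymbol s
 =\frac{\Gamma(1/4)^2}{\Gamma(l-1/2)}\,k^{l-3/2}\le Ck^{-3/2}\frac{(2k)^l}{l!}.
\]
For $l=0$, splitting $e^{kH_p}$ into two halves gives the same bound. Summing over $l_1+\dots+l_m=n$ and using $n^n\le e^nn!$, we obtain
\[
 |\M_\eps^{(n)}|\le(C_1Q/\Delta)^n\,e^{C\Delta^2Q}\prod_pCk_p^{-3/2}.
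\]
The choice $\Delta=1+2C_1Q$ is allowed when $c$ is small, and it gives \eqref{eq:bound}.

For absolute convergence, expand \eqref{eq:M} into words. The words with $n$ factors $L$ and $n'$ factors $H_p$ have total coefficient $Q^{n+n'}/(n!\,n'!)$. Each such word is bounded by $C^m(Cn/\Delta)^n(C\eps^{-2})^{n'}$. The resulting double series converges for the same $\Delta$, provided that $C_1$ is large enough.
\end{proof}

\subsection{Passage to the Brownian functional}

\begin{proposition}\label{prop:limit}
Let $\tau_1\ge\dots\ge\tau_m$. Suppose that each $v_p$ satisfies the hypotheses of Lemma~\ref{lem:conv} with $\tau=\tau_p$. Then
\[
 \lim_{\eps\to0}\M_\eps(\bk;\boldsymbol v)=e^{-\sum_pk_p\tau_p^2/4}\,\mathbf L_b[\bk;\bt].
\]
\end{proposition}
\begin{proof}
By \eqref{eq:bound} we may pass to the limit for each $n$ separately. In \eqref{eq:block}, replace each $L$ by one of its terms $bD$, $p_dS^d$ or $p_{-d}w^d$. We have $[p_{-d},p_d]=d/\theta$. So the factor acting on $\Lambda$ contributes a sum over pairings in which each $p_{-d}$ is matched with a $p_d$ to its right.

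Fix the order of the terms and a pairing, with $r$ pairs of sizes $d_1,\dots,d_r$. The $j$th pair has weight
\[
 \eps^2d_j/\theta=(1+b)\,h^j\,\eps,\qquad h^j=\eps d_j ,
\]
so the sum over $d_j$ is a Riemann sum for $(1+b)h^j\,\dd h^j$. What remains is a product of $m$ scalars computed in $\ell^2$. In the $p$th scalar the semigroups $e^{sH_p}$ alternate with the operators $b\eps\mathsf PD$, $\mathsf PS^{d_j}$ and $\mathsf Pw^{d_j}$.

We first find a dominating function. Repeat the proof of Proposition~\ref{prop:bound} for this single term. In the definition of $\mathsf E$, replace $\deg$ by the total size of the pairs whose right member has been applied and whose left member has not. Then $\mathsf PS^{d_j}$ and $\mathsf Pw^{d_j}$ are uniformly bounded in $\|\cdot\|_\delta$. The operator $S^{d_j}$ only sees components with $D\ge d_j$, so lowering $\delta$ by $1$ at that place gains a factor $e^{-h^j}$. Each $\eps D$ costs a constant if we lower $\delta$ by $1$. Start from $\delta=n+1$. The product of the scalars, including the prefactor in \eqref{eq:M}, is then at most $C\prod_je^{-h^j}$ times an integrable function of the times. For bounded $h^j$, the same estimate shows that all the rescaled intermediate vectors are bounded in the norm $\|e^{\eps D}\cdot\|$.

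Now fix the times and let $h^j$ converge. The operator $\mathsf P$ converges strongly to $1$. The operators $S^{d_j}$ and $w^{d_j}$ converge strongly to the translations $f(x)\mapsto f(x+h^j)$ and $f(x)\mapsto f(x-h^j)\mathbf 1_{x>h^j}$. By the weighted bound, $\eps D$ may be replaced in the limit by multiplication by $x$. Lemma~\ref{lem:conv} handles the semigroups and the two ends of each block, and its constants cancel $c_*^{-m}$.

Read the limiting integral from left to right. It describes a path that vanishes at each $Q_p$ and moves with the kernel $\mathbf F^{\tau_p}$ in the $p$th block. The path jumps down by $h^j$ at the left member of the $j$th pair, and up by $h^j$ at the right member. It collects a factor $bx$ at each of the other $n-2r$ insertions. By the Markov property, these factors give the term of degree $n-2r$ in the expansion of $\E\exp(b\int\mathfrak B)$.

It remains to remove the drift using \eqref{eq:drift}. The path starts and ends the $p$th block at $0$. So the differences $x-y$ over its continuous pieces add up to the sum $\mathcal J_p$ of its signed jumps in that block. The drift thus contributes $\prod_pe^{-k_p\tau_p^2/4+\tau_p\mathcal J_p/2}$, and $\prod_pe^{\tau_p\mathcal J_p/2}$ is the exponential factor in \eqref{eq:L}. Labeling the pairs produces the factor $1/r!$.

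Finally, Proposition~\ref{prop:bound} also holds with $|b|D$ in place of $bD$. All limiting terms are then nonnegative, so \eqref{eq:bound} shows that the limiting series converges absolutely. It may therefore be rearranged into \eqref{eq:L}.
\end{proof}

\section{Identification of the limit}\label{sec:DBM}

Let $y_1(t)\ge\dots\ge y_N(t)$ be Dyson Brownian motion started at zero \cite{CL}:
\[
 \dd y_i=\theta\sum_{j\ne i}\frac{\dd t}{y_i-y_j}+\dd W_i ,
\]
where the $W_i$ are independent standard Brownian motions. Put $\mathcal P_i(\tau)=\A_i(\tau)-\tau^2/4$. After expanding the centering, \cite[Theorem~1.6]{GXZ} states that for every $\beta>0$,
\begin{equation}\label{eq:GXZ}
 \widetilde y_i(\tau):=N^{-1/3}\Bigl(y_i\bigl(\theta^{-1}(N+\tau N^{2/3})\bigr)-2N-\tau N^{2/3}\Bigr)\Longrightarrow\mathcal P_i(\tau),
\end{equation}
uniformly on compact sets and jointly for finitely many $i$. We will also use an elementary bound. For points $u_1\ge u_2\ge\cdots$,
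\begin{equation}\label{eq:tail}
 \sum_{i>n}e^{ku_i}\le e^{ku_n/2}\sum_ie^{ku_i/2}\le\frac1n\Bigl(\sum_ie^{ku_i/2}\Bigr)^2 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:laplace}]
As in \cite{GXZ}, we use the Dunkl operators
\[
 \mathcal T_i=\partial_i+\theta\sum_{j\ne i}\frac{1-s_{ij}}{x_i-x_j},
\]
where $s_{ij}$ exchanges $x_i$ and $x_j$. By It\^o's formula, the generator of $y$ on symmetric polynomials is $\frac12\sum_i\mathcal T_i^2$. The bilinear form $(f,g)\mapsto(f(\mathcal T)g)(0)$ is symmetric \cite{Du}, and multiplication by $f$ is adjoint to $f(\mathcal T)$ in this form. So for symmetric polynomials $f_p$ and $t_1\ge\dots\ge t_m$,
\[
 \E\prod_pf_p(y(t_p))=\Bigl[f_1(\mathcal T)e^{(t_1-t_2)p_2/2}f_2(\mathcal T)\cdots f_m(\mathcal T)e^{t_mp_2/2}\Bigr](0).
\]
Moving the exponentials to the left replaces $\mathcal T_i$ by $\mathcal T_i+t_px_i$ in $f_p$.

Write $w=x_1$. For $f\in\Lambda$, a direct computation (compare \cite{SV}) gives
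\begin{align*}
 \theta^{-1}\mathcal T_1(w^jf)&=\Bigl((bj+N\mathbf 1_{j\ge1})w^{j-1}+\sum_{d=1}^{j-1}p_dw^{j-1-d}+\sum_{d\ge1}w^{j+d-1}p_{-d}\Bigr)f\\
 &=S(N+L)(w^jf).
\end{align*}
Summing over the choice of the distinguished variable sends $w^jf$ to $p_jf$ for $j\ge1$, and sends $f$ to $Nf$. This map is $\ev(N+L)$ with $w_0=0$. Conjugation by $\theta^{\mathsf E}$ preserves it, and turns $\theta S(N+L)+tw$ into $T(N/w+\theta tw)+SL$.

Set $\eps=N^{-1/3}$. It follows that $\E\prod_p\sum_ie^{k_p\widetilde y_i(\tau_p)}$ is given by \eqref{eq:M} with
\[
 v_p=w+w^{-1}-2+\eps\tau_p(w-1),\qquad\mathsf P=S,\qquad g_*=1,\qquad c_*=1,
\]
except that each $\ev$ is replaced by $\ev+\eps^3\ev L$. The expansion into moments is legitimate because $y$ has Gaussian tails.

The extra terms are negligible. In the proof of Proposition~\ref{prop:bound}, they replace the end $\eps^{-3/2}\ev e^{sH_p}$ of a block by $\eps^{3/2}\ev Le^{sH_p}$. By Lemma~\ref{lem:L} this has norm $O(\eps^{1/2})$ if we lower $\delta$ by $1$. Starting that proof from $\delta=\Delta+m$ shows that their total is $O(\eps^{1/2})$. Proposition~\ref{prop:limit} now gives
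\[
 \E\prod_p\sum_ie^{k_p\widetilde y_i(\tau_p)}\longrightarrow e^{-\sum_pk_p\tau_p^2/4}\,\mathbf L_b[\bk;\bt].
\]
In particular, all moments of these sums are bounded. By \eqref{eq:GXZ} and \eqref{eq:tail}, the sums converge jointly in distribution to $\sum_ie^{k_p\mathcal P_i(\tau_p)}$. Uniform integrability proves the identity. The upper bound follows from \eqref{eq:bound}, because $\mathbf L_b[\bk;\bt]\le\mathbf L_b[\bk;\boldsymbol0]$.
\end{proof}

\section{Edge limit of general Jack processes}\label{sec:edge}

\subsection{The choice of a circle}

Assume (A1)--(A3). Choose $z_-<s_-$ with $z_-s'_-<1$, which is possible by (A1).

\begin{lemma}\label{lem:circle}
Let $z_+\in\mathsf G$. On the circle with diameter $[z_-,z_+]$ we have
\[
 V(z_+)-\Re V(z)\ge c|z-z_+|^2 .
\]
In particular, $V''>0$ at every critical point in $\mathsf G$, so there is at most one. The same holds for $V_t$, if it is not identically zero.
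\end{lemma}
\begin{proof}
Let $\phi(z)=1/(z-s)$ with $s\in[s_-,s_+]$, or $\phi(z)=z/(1-sz)$ with $s\in[s'_-,s'_+]$. In both cases $\phi(z_-)<0<\phi(z_+)$, and $\phi$ maps the circle onto the circle with diameter $[\phi(z_-),\phi(z_+)]$. Therefore
\[
 \phi(z_+)-\Re\phi(z)=\frac{|\phi(z)-\phi(z_+)|^2}{\phi(z_+)-\phi(z_-)}\ge c|z-z_+|^2,
\]
uniformly in $s$. Integrating over $s$ gives the inequality. At a critical point, expanding it to second order gives $V''(z_+)>0$.
\end{proof}

Let $z_N\to z_c$ be the critical point of $V_0$ in $\mathsf G$. Put
\[
 w_0=\frac{|z_-|-z_c}{|z_-|+z_c},\qquad R=\frac{z_N}{1-w_0},\qquad\eps=\frac{1-w_0}\chi,\qquad\mathsf P=\frac{1-w_0S}{1-w_0}.
\]
The map $z=R(w-w_0)$ sends $1$ to $z_N$, and $-1$ to a point that tends to $z_-$. So Proposition~\ref{prop:moment} applies for large $N$. Define
\[
 v_t(w)=\eps^2\chi^{-1}\bigl(\widetilde V_t(w)-V_t(z_N)\bigr).
\]
Then
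\[
 \chi^{-1}\bigl(T(\widetilde V_t)+(1-w_0S)L-V_t(z_N)\bigr)=\eps^{-2}T(v_t)+\eps\mathsf PL .
\]

From now on $\tau$ lies in a fixed compact interval and $t=t(\tau)$. By (A2), $v_t$ converges on a thin annulus to a symbol $v_*$ with $v_*(1)=v_*'(1)=0$ and $v_*''(1)=2$. On $|w|=1$ we have $(w-1)^2/w=-|w-1|^2$. Hence Lemma~\ref{lem:circle} gives $\Re g_*>0$ there, and so on a thin annulus. By (A3) and Vitali's theorem, $V_t'(z_N)=\tau\chi^2/z_c+o(\chi^2)$ uniformly in $\tau$. Consequently
\begin{equation}\label{eq:scaling}
 \frac{v_t'(1)}\eps\to\tau,\qquad\|v_t-v_{t'}\|\le\frac{C|t-t'|}N,\qquad
 \frac{V_t(z_N)-\mathfrak e_t}\chi\to\frac{\tau^2}4 .
\end{equation}
Put $Y_i(\tau)=\chi^{-1}(x_i(\lambda(t))-V_t(z_N))$. By the last limit, it suffices to compare $Y_i$ with $\mathcal P_i$.

Let $\mu_\tau$ be the image of $(c_*\eps^3)^{-1}\K_{\lambda(t)}$ under $x\mapsto\chi^{-1}(x-V_t(z_N))$. Let $\mu_\tau^\infty=\sum_i\delta_{\mathcal P_i(\tau)}$. Write $Z_\tau(k)=\int e^{ky}\mu_\tau(\dd y)$, and define $Z^\infty_\tau(k)$ from $\mu_\tau^\infty$ in the same way. By Proposition~\ref{prop:moment}, \eqref{eq:M} is the moment series of the finite measure $\E[\mu_{\tau_1}\otimes\dots\otimes\mu_{\tau_m}]$. Its absolute convergence, together with H\"older's inequality, gives the required exponential integrability. Hence for $Q\le c/\eps$,
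\begin{equation}\label{eq:ZM}
 \E\prod_{p=1}^mZ_{\tau_p}(k_p)=\M_\eps(\bk;v_{t(\tau_1)},\dots,v_{t(\tau_m)}).
\end{equation}

\subsection{Tightness and convergence of the transition measures}

\begin{lemma}\label{lem:tight}
Fix $\bar k>0$ and put $\widehat Z_\tau(k)=k^{3/2}Z_\tau(k)$. Uniformly in $k\in(0,\bar k]$, in $\tau_1\ge\tau_2\ge\tau_3$ and in large $N$,
\[
 \E\bigl[(\widehat Z_{\tau_1}-\widehat Z_{\tau_2})^2(\widehat Z_{\tau_2}-\widehat Z_{\tau_3})^2\bigr]\le C(\tau_1-\tau_3)^2,\qquad
 \mathbb P\Bigl(\sup_\tau\widehat Z_\tau\ge x\Bigr)\le Cx^{-4}.
\]
\end{lemma}
\begin{proof}
Let $t_j=t(\tau_j)$, and write $v_j$ for $v_{t_j}$. Put $d_1=(t_1-t_2)N^{-2/3}$ and $d_2=(t_2-t_3)N^{-2/3}$. We may assume that both are nonzero. Then $d_1+d_2\le C(\tau_1-\tau_3)$.

Expand the product and apply \eqref{eq:ZM}. The expectation becomes a fixed linear combination $F(v_1,v_2,v_3)$ of the quantities $k^6\M_\eps(k,k,k,k;\cdot)$. This combination cancels identically when $v_1=v_2$ or $v_2=v_3$. Consider
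\[
 (\zeta,\zeta')\mapsto F\bigl(v_2+\zeta(v_1-v_2),\;v_2,\;v_2+\zeta'(v_3-v_2)\bigr),\qquad|\zeta|\le\frac d{d_1},\quad|\zeta'|\le\frac d{d_2},
\]
where the constant $d$ exceeds all possible values of $d_1$ and $d_2$. By \eqref{eq:scaling}, these symbols are admissible for a suitable $C_0$. So by Proposition~\ref{prop:bound} the function is holomorphic and bounded by a constant. It vanishes on both axes. The Schwarz lemma, applied in each variable, bounds its value at $(1,1)$ by $Cd_1d_2$. This proves the first estimate.

By \eqref{eq:bound} we have $\E\widehat Z_\tau^4\le C$ at the two ends of the time interval. The second estimate then follows from the maximal inequality \cite[Theorem~10.3]{Bi}.
\end{proof}

\begin{lemma}\label{lem:Z}
Jointly for rational $k>0$, the processes $\tau\mapsto Z_\tau(k)$ converge in distribution, uniformly in $\tau$, to the continuous processes $Z_\tau^\infty(k)$.
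\end{lemma}
\begin{proof}
We use the standard passage from Laplace transforms to moment measures; see \cite{So}. By \eqref{eq:ZM}, Proposition~\ref{prop:limit} and Theorem~\ref{thm:laplace}, all joint moments of the $Z_\tau(k)$ converge to those of the $Z^\infty_\tau(k)$. These moments are the Laplace transforms of the measures $\E[\mu_{\tau_1}\otimes\dots\otimes\mu_{\tau_m}]$, which therefore converge vaguely. In other words, all joint moments of the variables $\int f\,\dd\mu_\tau$ with $f\in C_c(\R)$ converge.

The limiting moments determine the law. Indeed, for $k\le1$ we have $|\int f\,\dd\mu^\infty_\tau|\le C_fZ^\infty_\tau(k)$. The bound in Theorem~\ref{thm:laplace} with $k=m^{-2/3}$ then gives
\[
 \E\Bigl|\int f\,\dd\mu_\tau^\infty\Bigr|^m\le(C_fm)^m .
\]
So the variables $\int f\,\dd\mu_\tau$ converge jointly in distribution. The inequality
\[
 \int_{|y|>M}e^{ky}\,\dd\mu_\tau\le e^{-kM/2}\bigl(Z_\tau(k/2)+Z_\tau(2k)\bigr)
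\]
extends this convergence to the $Z_\tau(k)$.

The maximal bound of Lemma~\ref{lem:tight} passes to the limit over finite sets of times. Since the curves $\mathcal P_i$ are continuous, $\sup_\tau Z_\tau^\infty(k/2)$ is almost surely finite. By \eqref{eq:tail}, the series $Z_\tau^\infty(k)$ then converges uniformly, so it is continuous. Finally, Lemma~\ref{lem:tight} and Chentsov's criterion \cite[Theorem~13.5]{Bi} give convergence in the Skorokhod topology. The convergence is uniform because the limit is continuous.
\end{proof}

\subsection{Removing the weights}

The atoms of $\mu_\tau$ do not have unit mass. To pass to the particles we use \eqref{eq:arg}, which only requires $G_\lambda$ to be asymptotically constant near the edge. For $\Im\zeta>0$ put
\[
 \mathcal G_\tau(\zeta)=\frac{G_{\lambda(t)}(V_t(z_N)+\chi\zeta)}{c_*\eps^3}
 =\frac\eps{1-w_0}\int\frac{\mu_\tau(\dd y)}{\zeta-y}.
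\]

\begin{lemma}\label{lem:G}
For each fixed $\zeta$ we have $\sup_\tau|\mathcal G_\tau(\zeta)-1|\to0$ in probability.
\end{lemma}
\begin{proof}
Fix $\Theta>0$ and put $k_0=\Theta\eps^2$. Then
\begin{equation}\label{eq:split}
 (1-w_0)\mathcal G_\tau(\zeta)=\int_0^\Theta e^{-s\eps^2\zeta}\,\eps^3Z_\tau(s\eps^2)\,\dd s
 +\eps\int\frac{e^{-k_0(\zeta-y)}}{\zeta-y}\,\mu_\tau(\dd y).
\end{equation}
Consider the first term. Fix $s>0$ and take $k_p=s\eps^2$ in \eqref{eq:ZM}. By \eqref{eq:bound}, the terms with $n\ge1$ contribute $O(\eps^2)$ to the $m$th moment of $\eps^3Z_\tau(s\eps^2)$. The term $n=0$ tends to $(\ell(s)/c_*)^m$. So $\eps^3Z_\tau(s\eps^2)\to\ell(s)/c_*$ in $L^2$ for each $\tau$. Since Lemma~\ref{lem:tight} is uniform in $k$, Chentsov's criterion and the maximal bound improve this to
\[
 \E\sup_\tau|\eps^3Z_\tau(s\eps^2)-\ell(s)/c_*|\to0 .
\]
For $s\le\Theta$ we have $\eps^3Z_\tau(s\eps^2)\le c_*^{-1}+\eps^3Z_\tau(k_0)$. By dominated convergence, the first term of \eqref{eq:split} tends to $c_*^{-1}\int_0^\Theta\ell$, uniformly in $\tau$ and in $L^1$.

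For the second term, let $k$ run over the numbers $2^jk_0\le1$ with $j\geq0$. For all real $y$,
\[
 \frac{e^{k_0y}}{1+|y|}\le C\sum_kke^{ky}.
\]
To see this, keep the largest $k$ if $y\ge-1$, a value $k\asymp1/|y|$ if $-1/k_0\le y<-1$, and $k=k_0$ otherwise. By Lemma~\ref{lem:tight}, for large $N$ the expected supremum of the second term is at most
\[
 C\eps\sum_kk^{-1/2}\le C\Theta^{-1/2}.
\]
Let $\Theta\to\infty$, and use $\int_0^\infty\ell=(1-w_0)c_*$ from Lemma~\ref{lem:conv}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first record a deterministic bound. We have $x_1\le CN(1+Y_1^+)$ and $\eps^3\asymp N^{-1}$. So Lemma~\ref{lem:mass} gives
\begin{equation}\label{eq:count}
 i\le C(1+Y_1^+)\,\mu_\tau([Y_i,\infty)),\qquad1\le i\le N .
\end{equation}
The case $i=1$ implies
\begin{equation}\label{eq:top}
 e^{kY_1/2}\le C_k(1+Z_\tau(k)).
\end{equation}

By Lemma~\ref{lem:tight}, the variables $\Xi=\sum_{j\ge0}2^{-j/4}\sup_\tau\widehat Z_\tau(2^{-j})$ are tight. A dyadic decomposition gives, for $M\ge1$,
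\begin{equation}\label{eq:lower}
 \int_{y<-M}y^{-2}\,\mu_\tau(\dd y)\le C\,\Xi\,M^{-1/4}.
\end{equation}
Take any subsequence. After passing to a further one and using Skorokhod's representation, we may assume that almost surely $\Xi$ stays bounded and the convergences in Lemmas~\ref{lem:Z} and~\ref{lem:G} hold for all rational $k$ and $\zeta$. Fix such an outcome, and any sequence $\tau_N\to\tau$.

Convergence of the Laplace transforms shows that $e^y\mu_{\tau_N}(\dd y)\to e^y\mu_\tau^\infty(\dd y)$ weakly. Together with \eqref{eq:lower}, this gives
\[
 -\chi\Im\mathcal G_{\tau_N}(\zeta)=\int\frac{\Im\zeta}{|\zeta-y|^2}\,\mu_{\tau_N}(\dd y)
 \longrightarrow\int\frac{\Im\zeta}{|\zeta-y|^2}\,\mu^\infty_\tau(\dd y).
\]
Let $\xi_N$ be the sum over $i\ge1$ of the uniform probability measures on $[Y_i(\tau_N)-\chi^{-1},Y_i(\tau_N)]$. By \eqref{eq:arg},
\[
 -\chi\arg\mathcal G_{\tau_N}(\zeta)=\int\frac{\Im\zeta}{|\zeta-y|^2}\,\xi_N(\dd y).
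\]
Since $\mathcal G_{\tau_N}(\zeta)\to1$, the ratio of its argument to its imaginary part tends to $1$. So the Poisson integrals of $\xi_N$ converge to those of $\mu_\tau^\infty$. By uniqueness of the Herglotz representation, $\xi_N\to\mu_\tau^\infty$ vaguely.

By \eqref{eq:top}, $Y_1(\tau_N)$ is bounded above, so no particle escapes to $+\infty$. Hence $Y_i(\tau_N)\to\mathcal P_i(\tau)$ for every $i$. The sequence $\tau_N\to\tau$ was arbitrary, so the convergence is uniform. With \eqref{eq:scaling}, this proves the first assertion.

For the moments, \eqref{eq:count} bounds the number of $i\le N$ with $Y_i\ge y$ by $C(1+Y_1^+)\mu_\tau([y,\infty))$. Integrate this against $ke^{ky}\dd y$, and use $Y_i\le Y_1-(i-1)/\chi$ for $i>N$. We obtain
\[
 \sum_{i\ge1}e^{kY_i}\le C(1+Y_1^+)Z_\tau(k)+C_ke^{kY_1}.
\]
By \eqref{eq:top} and \eqref{eq:ZM}, every moment of the left side is bounded as $N\to\infty$. By \eqref{eq:tail} and the first assertion, these sums converge jointly in distribution. So their joint moments converge, and Theorem~\ref{thm:laplace} evaluates the limit.
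\end{proof}

\section{Proofs of the applications}\label{sec:cor}

\begin{proof}[Proof of Corollary~\ref{cor:rho}]
(i) Take $[s_-,s_+]=[0,1]$ and $[s'_-,s'_+]=[-\theta\beta_1,\alpha_1]$. Then (A1) and (A3) hold, with
\[
 W(z)=\int\frac{z\,\nu_\rho(\dd s)}{1-sz},\qquad V(z)=\frac1{z-1}+aW(z).
\]
The equation $V'(z)=0$ reads
\[
 a\int\Bigl(\frac{z-1}{1-sz}\Bigr)^2\nu_\rho(\dd s)=1 .
\]
On $(1,1/\alpha_1)$ the integral increases from $0$. Its supremum is infinite if $\alpha_1>0$, and equals $\int s^{-2}\nu_\rho(\dd s)$ if $\alpha_1=0$. In both cases the supremum is $1/a_\rho$. So (A2) holds when $a>a_\rho$.

(ii) The transition probabilities are the coefficients in
\[
 \prod_{i\le N}\prod_{l\le r}\frac{1+\theta\beta_lx_i}{1+\theta\beta_l}\cdot\frac{J_\lambda(x)}{J_\lambda(1^N)}
 =\sum_\mu\mathbb P(\lambda\to\mu)\frac{J_\mu(x)}{J_\mu(1^N)}.
\]
Replace $x_i$ by $1/x_i$, and use the standard identity
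\[
 (x_1\cdots x_N)^MJ_\lambda(1/x)=J_{(M-\lambda_N,\dots,M-\lambda_1)}(x).
\]
This shows that the complement of $\lambda(n)$ in the $N\times nr$ rectangle is a process of the same type, with parameters $1/(\theta^2\beta_l)$. The transpose of this complement is $\kappa(n)$.

The automorphism $p_d\mapsto(-1)^{d-1}\theta^{-1}p_d$ is an isometry from the scalar product with parameter $\theta$ to the one with parameter $1/\theta$. It maps $J_\lambda$ to a multiple of $J_{\lambda'}$ \cite[Chapter~VI, Section~10]{Mac}. It carries $\Gamma^\pm(\sigma)$ to $\Gamma^\pm(\sigma')$, where $p_d(\sigma')=(-1)^{d-1}\theta p_d(\sigma)$. So transposition gives a Jack process with parameter $1/\theta$, in which each measure $\nu$ is reflected and multiplied by $\theta$. This yields the stated symbol, for which (A1) and (A3) are immediate.

The derivative of the limiting symbol at $0$ is $-\theta+a\sum_l(\theta\beta_l)^{-1}$, which is negative because $a<a_\rho$. The symbol tends to $+\infty$ at $\theta\beta_r$. Hence (A2) holds. The critical value is less than the value $\theta$ at $0$, so $\kappa_1/N$ converges in probability to a number less than $1$. This proves the assertion about frozen rows.
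\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:planch}]
Put $N=(n/\theta)^{1/2}$. Let $A_t$ and $B_t$ be the Plancherel specializations with $\gamma=N$ and $\gamma=N+t$. Then $V_t(z)=N/z+(N+t)z$, and (A1)--(A3) hold with
\[
 z_c=1,\qquad W(z)=z,\qquad\chi=N^{1/3},\qquad\mathfrak e_t=2\sqrt{N(N+t)} .
\]
This Jack process has the same law as $\lambda^{(\Pi(\theta N(N+t)))}$, where $\Pi$ is an independent Poisson process of rate one.

With probability tending to one, $|\Pi(s)-s|\le\frac12\theta N^{7/6}$ for all $s\le2n$. On this event $\lambda^{(n_\tau)}$ lies between the Jack process at the times $t(\tau)\pm\lceil N^{1/6}\rceil$, uniformly for bounded $\tau$. Such a time shift changes $\tau$ by $o(1)$ and changes $\mathfrak e_t$ by $o(\chi)$. The claim now follows from Theorem~\ref{thm:main} and the continuity of the $\A_i$.
\end{proof}

\end{document}
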